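# The space of marked groups is the universal effectively closed set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the space $\mathcal G_m$ of $m$-generated marked groups, $m\ge2$, up to computable homeomorphism. Every effectively closed subset of Cantor space is computably homeomorphic to a clopen subset of $\mathcal G_m$, and this property characterizes $\mathcal G_m$ among effectively closed sets. In particular the homeomorphism type does not depend on $m$. It is that of the Stone space of first-order logic, and its Cantor–Bendixson rank is the Church–Kleene ordinal. We deduce that $\mathcal G_m$ is not homeomorphic to any computable Polish space, and that it carries a discontinuous Markov computable function. This answers questions of Grigorchuk, Cornulier and Rauzy.

## 1. Introduction

Brattka and Rauzy [BR] develop computable topology for spaces that have an effective base but need not have a dense computable sequence. They characterize the spaces that computably embed in the Hilbert cube, and they prove that a dense computable sequence exists exactly when open choice is computable.

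The first natural Polish space without such a sequence was found by Rauzy [R1]. It is Grigorchuk's space of marked groups [G1],
$$\mathcal G_m=\{N: N\trianglelefteq F_m\}\subseteq 2^{F_m},$$
where $F_m$ is free of rank $m$ and $N$ is identified with $F_m/N$. We show that, among computably compact totally disconnected subspaces of the Hilbert cube, this example contains every other as a clopen subset, and that this determines it.

### Previously known results

*Topology.* Grigorchuk asked for the Cantor–Bendixson rank of $\mathcal G_m$ and for a description of the groups in its perfect kernel [G2]. The isolated points were studied in [CGP]. The best lower bound on the rank that I know is $\omega^\omega$, due to Cornulier [C]. He asked whether the rank exceeds $\omega^\omega$. He also left open whether it depends on $m$, and raised the problem of identifying $\mathcal G_m$ as a topological space.

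*Computability.* Rauzy [R1] proved that the space of marked groups has no computable Polish presentation for its standard ultrametric, and left open the case of other compatible metrics. He showed that the continuity theorems of Ceitin and Moschovakis do not apply to it, and asked whether its Markov computable functions are nevertheless continuous. See also [R2].

*Embeddings.* The Boone–Higman conjecture was recently proved [O]: every finitely generated group with solvable word problem embeds in a finitely presented simple group. This supplies isolated points of $\mathcal G_m$. We need to prescribe entire open subsets.

### New results

A subset of Cantor space is *effectively closed* if its complement is a computably enumerable (c.e.) union of basic clopen sets. The space $\mathcal G_m$ is effectively closed. If $\Lambda$ is given by a finite presentation on two generators, then
$$\mathcal Q(\Lambda)=\{N\trianglelefteq\Lambda:\ \Lambda/N\text{ is non-abelian}\}$$
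is a clopen subset of $\mathcal G_2$, which is in turn clopen in $\mathcal G_m$. Throughout, $m\ge 2$.

**Theorem 1 (Universality).** *From an index of an effectively closed set $P\subseteq2^{\mathbb N}$ one can compute a finite two-generator presentation of a group $\Lambda$ such that $P$ is computably homeomorphic to $\mathcal Q(\Lambda)$. The homeomorphism takes the lexicographic order to inclusion.*

Call an effectively closed set *universal* if every effectively closed set is computably homeomorphic to a clopen subset of it.

**Theorem 2 (Homeomorphism type).** *Up to computable homeomorphism there is exactly one universal effectively closed set. Each of the following is universal:*

1. *$\mathcal G_m$;*
2. *$\{0^\infty\}\cup\bigcup_e0^e1P_e$, where $(P_e)$ is the standard list of effectively closed sets;*
3. *the space of normal subgroups of any finitely presented group that maps onto $F_2$;*
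4. *the space of all subgroups of $F_2\times F_2$.*

Hanf's theorem [Ha] (see also [HM, Pe]) says that the Stone space of complete first-order theories of one binary relation is universal. So $\mathcal G_m$ is computably homeomorphic to that space too.

**Theorem 3 (Cantor–Bendixson analysis).**

1. *The Cantor–Bendixson rank of $\mathcal G_m$ is $\omega_1^{CK}$, the first non-computable ordinal. Every computable ordinal is the rank in $\mathcal G_m$ of a finitely presented two-generator group.*
2. *The set of finite $m$-generator presentations of groups in the perfect kernel of $\mathcal G_m$ is $\Sigma^1_1$-complete.*

The last theorem uses the terminology of [BR].

**Theorem 4 (Computable topology).**

1. *A represented space is computably homeomorphic to a clopen subset of $\mathcal G_m$ if and only if it is computably second countable, strongly computably regular, computably compact and totally disconnected.*
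2. *No computable Polish space has an open subset homeomorphic to $\mathcal G_m$. Consequently, no representation inducing the topology of $\mathcal G_m$ makes both a compatible metric and open choice computable.*
3. *There is a finitely presented marked group $\Lambda$ with solvable word problem such that:*
   - *$\Lambda$ is a limit of other marked groups with solvable word problem;*
   - *there is an algorithm which, given any program solving the word problem of a marked group $H$, decides whether $H=\Lambda$.*

   *Thus Markov computable functions on the space of marked groups need not be continuous.*

### Method

Section 3 enforces a c.e. set of implications "$g=1\Rightarrow h=1$" by finitely many relations, with linear control on the word problem of quotients. Section 4 applies this construction to its own output. The linear bound makes the process a contraction, which has a fixed point $N_p$ for each $p\in P$. The recursion theorem lets us enforce every implication that holds in all the $N_p$. Because the $N_p$ form a chain, these implications exclude all other normal subgroups.

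A self-encoding in which long codes shorten the recursive calls, followed by a mapping torus, is also the central device of [O], where it is carried out for monoids and algebras. Here it is carried out directly in groups, and for a whole compact family of quotients at once. No result of [O] is used. Enforcing implications by relations, without length bounds, goes back to work on existentially closed groups [Z]. Lemma 3.3 is a quantitative form of Higman's rope trick [Hi].

## 2. Conventions and quoted results

We write $F(X)$ for the free group on $X$ and $\langle\!\langle\cdot\rangle\!\rangle$ for normal closure. We put $[g,h]=ghg^{-1}h^{-1}$ and $g^t=t^{-1}gt$. The length of a word is $|u|$.

We use three standard consequences of effective compactness.

- **(E1)** The relation $P\subseteq D$, for $P$ effectively closed and $D$ clopen, is c.e. in their indices.
- **(E2)** If an oracle algorithm halts for every oracle, then the set of oracles accepting a given input is clopen and can be computed from the input.
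- **(E3)** A computable injection of an effectively closed set into Cantor space has effectively closed image and a computable inverse, uniformly. The same holds when the domain is a computably compact subset of the Hilbert cube (see [Pa]).

Besides Britton's lemma and the recursion theorem, the proof of Theorem 1 uses two results.

**(SC) Small cancellation** [LS, Theorem V.9.3]. Let $\mathcal R$ be a symmetrized subset of a free product satisfying $C'(\lambda)$, with $\lambda\le1/6$. Then every nontrivial element of $\langle\!\langle\mathcal R\rangle\!\rangle$ has a reduced factorization $u_1\sigma u_2$, where some cyclically reduced $r\in\mathcal R$ has a reduced factorization $r=\sigma\sigma'$ and $\sigma$ contains more than the fraction $1-3\lambda$ of the syllables of $r$.

**(UE) Undistorted embedding** [BORS, Theorem 1.1]. Every finitely generated group with solvable word problem embeds, with bounded length distortion, in a finitely presented group with solvable word problem. (The cited theorem gives the overgroup a computable isoperimetric function.)

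We also use the usual *free product algorithm*. To test whether a word is trivial in a free product, repeatedly delete a maximal nonempty one-factor subword that is trivial in its factor, and accept if the empty word is reached. Whatever answers it receives about the factors, this algorithm halts. It only asks about words obtained from the input by deleting letters.

## 3. Enforcing implications by finitely many relations

Let $X=\{x_0,x_1,\dots\}$, and let $a$ be a further letter. Give $x_i^{\pm1}$ weight $i+1$ and $a^{\pm1}$ weight $1$. The *weight* $\|u\|$ of a word is the sum of the weights of its letters. The weight of a group element is the least weight of a word representing it. There are finitely many words of each weight.

An *implication* is a pair $(g,h)$ of elements of a free group. A subset $M$ *satisfies* it if $g\in M\Rightarrow h\in M$.

Fix a c.e. set $\mathcal H$ of implications in $F(X)$. A *model* is a normal subgroup $M\trianglelefteq F(X)$ that satisfies $\mathcal H$ and does not contain $x_0$.

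**Proposition 3.1.** *There are a finite alphabet $Y\supseteq\{a,b\}$, a finite set $R\subseteq F(Y)$, a computable homomorphism $\theta:F(X)\to F(Y)$ and an integer $C$ with the following properties, where $M^+=\langle\!\langle R\cup\theta(M)\rangle\!\rangle$.*

1. *$\theta(x_0)=b$, and $\theta(x_i)$ lies in the commutator subgroup of $F(a,b)$ for $i\ge1$.*
2. *If $(g,h)\in\mathcal H$, then $\theta(h)\in\langle\!\langle R,\theta(g)\rangle\!\rangle$.*
3. *$\theta^{-1}(M^+)=M$ for every model $M$.*
4. *There is an oracle algorithm which, for every oracle $M\subseteq F(X)$ and input $u\in F(Y)$, halts and asks only about words of weight at most $C|u|$. If $M$ is a model, it decides whether $u\in M^+$.*

We prove this in two steps.

### From implications to a c.e. set of relations

Add to $\mathcal H$ the implications $(x_0,x_i)$ for $i\geq 1$. This does not change the models. List $\mathcal H$ computably as $(g_k,h_k)_{k\ge0}$. Computably choose odd integers $n_k$ with
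$$n_k\ge 200,\qquad n_k\ge\|g_k\|+\|h_k\|,\qquad n_{k+1}>n_k+200 .$$
For $1\le j\le100$ put $n_{k,j}=n_k+2j$. These numbers are odd and pairwise distinct, and $n_k\le n_{k,j}\le2n_k$. Define the words
$$r_k=h_k^{-1}\prod_{j=1}^{100}[a^{n_{k,j}},g_k].$$
Then $\|r_k\|\le600n_k$.

For a model $M$ put $A=F(X)/M$ and
$$S_M=(A*\langle a\rangle)/\langle\!\langle r_k:k\ge0\rangle\!\rangle .$$

**Lemma 3.2.** *For every model $M$, the group $A$ embeds in $S_M$. There is a single oracle algorithm which halts for every oracle, asks on input $u$ only about words of weight at most $16\|u\|$, and solves the word problem of $S_M$ when its oracle is a model $M$.*

*Proof.* If $g_k\in M$, then $h_k\in M$, so $r_k$ is already trivial in $A*\langle a\rangle$. Let $\mathcal R$ be the symmetrized set generated by the remaining $r_k$. We check that it satisfies $C'(1/30)$.

Suppose $g_k\notin M$. If $g_k^{-1}h_k^{-1}\ne1$ in $A$, the cyclic word $r_k$ has 400 syllables, and the cyclic sequence of its $a$-exponents is
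$$n_{k,1},\,-n_{k,1},\,n_{k,2},\,-n_{k,2},\dots,n_{k,100},\,-n_{k,100}.$$
Otherwise it has 398 syllables, and the last and first exponents merge into $-198$. In both cases each syllable has weight at most $2n_k$.

Call two consecutive $a$-exponents a *marker* if the first is odd and negative and the second is odd and positive. In $r_k^{\pm1}$, any four consecutive $a$-exponents include a marker. The markers of $r_k$ have the form $(-n_{k,j},n_{k,j+1})$, and those of $r_k^{-1}$ have the form $(-n_{k,j+1},n_{k,j})$, with $j$ taken modulo 100. So a marker determines $k$, the sign, and the position in the cyclic word.

Each element of $\mathcal R$ is a cyclic shift of one of these words, possibly with one syllable split between its two ends. Suppose $r,r'\in\mathcal R$ have the same first nine syllables. Their syllables in positions 2 to 9 include a common marker. Conjugating by the common prefix before that marker turns $r$ and $r'$ into the same cyclic shift, so $r=r'$. Hence pieces have at most $9<398/30$ syllables, and $C'(1/30)$ holds.

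Let $u$ be a word that is trivial in $S_M$ but not in $A*\langle a\rangle$. By (SC) there are reduced factorizations $u=u_1\sigma u_2$ and $r=\sigma\sigma'$, where $r$ is a cyclic shift of some $r_k^{\pm1}$, $\sigma$ has at least 350 syllables, and $\sigma'$ has at most 50. In particular $u\notin A$, so $A$ embeds.

All $a$-syllables of $\sigma$, with at most one exception, have weight at least $n_k$. Hence
$$\|\sigma\|\ge150n_k>100n_k\ge\|\sigma'\|.$$
Weight is additive over reduced factorizations in a free product. Thus $u'=u_1\sigma'^{-1}u_2$ has weight less than $\|u\|$, and $u=u_1ru_1^{-1}u'$. Moreover, $r$ is conjugate to $r_k^{\pm1}$ by a word of weight at most $600n_k\le4\|u\|$. We have therefore found $k$, a sign, and words $v,u'$ with
$$u=v\,r_k^{\pm1}v^{-1}u'\ \text{ in }A*\langle a\rangle,\qquad150n_k\le\|u\|,\quad\|v\|\le5\|u\|,\quad\|u'\|<\|u\|.\tag{1}$$

The algorithm is as follows. If $u=1$ in $A*\langle a\rangle$, accept. Otherwise test the finitely many candidates for (1). If one succeeds, replace $u$ by $u'$ and repeat. If none does, reject.

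Each test applies the free product algorithm to a word of weight at most $(1+5+4+5+1)\|u\|=16\|u\|$. The weight of the current word decreases at each round, so the algorithm halts for every oracle. The preceding argument shows that it is correct for models. ∎

### From a c.e. set of relations to a finite one

**Lemma 3.3.** *Let $W=\{w_0,w_1,\dots\}\subseteq F(a,b)$ be computably listed. There are a finite alphabet $Y\supseteq\{a,b\}$, a finite set $R\subseteq F(Y)$ and an integer $D\geq1$ such that:*

1. *$W\subseteq\langle\!\langle R\rangle\!\rangle$.*
2. *If $W\subseteq N\trianglelefteq F(a,b)$, then $\langle\!\langle R\cup N\rangle\!\rangle\cap F(a,b)=N$.*
3. *A single oracle algorithm decides $u\in\langle\!\langle R\cup N\rangle\!\rangle$ from any such $N$. For every oracle it halts and asks only about words of length at most $2D|u|$.*

*Proof.* In the free group on $\hat a,\hat b,c,d$, put $d_k=c^{-k}dc^k$, and let $\hat w_k$ be the copy of $w_k$ in the letters $\hat a,\hat b$. Define
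$$L=\langle\hat a,\hat b,c,d,q\mid q^{-1}d_kq=\hat w_kd_k\ \ (k\ge0)\rangle .$$

The elements $d_k$ freely generate a subgroup with decidable membership: rewrite a word in $c,d$ of $c$-exponent sum zero in the $d_k$, $k\in\mathbb Z$, and check that no negative index occurs. The same holds for the elements $\hat w_kd_k$: delete $\hat a,\hat b$, rewrite in the $d_k$, lift back, and compare with the given word. So $L$ is an HNN extension of a free group, and Britton's lemma solves its word problem.

By (UE), $L$ embeds in a finitely presented group $K$ with solvable word problem, in such a way that elements of $L$ of $K$-length at most $n$ have $L$-length at most $Dn$. We may assume that the generating set $Y_K$ of $K$ includes the five generators of $L$. Given a word $\kappa$ in $Y_K$, an exhaustive search decides whether $\kappa\in L$. If so, it finds an $L$-word $l$ equal to $\kappa$ with $|l|\le D|\kappa|$.

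For an $L$-word $l$, let $\pi(l)\in F(a,b)$ be obtained by deleting $c,d,q$ and removing hats. Put $Y=Y_K\sqcup\{a,b,s\}$. Let $R$ consist of:

- the relators of $K$;
- the commutators of $a$ and $b$ with the letters of $Y_K$;
- the relations $s^{-1}ls=l\,\pi(l)$ for the five generators $l$ of $L$.

The last relation then holds modulo $R$ for every $L$-word $l$. Taking $l$ to be the $k$-th relator of $L$ gives $w_k=1$. This proves (1).

If $W\subseteq N$, then $\pi$ induces a homomorphism $L\to F(a,b)/N$. Hence $\langle Y\mid R\cup N\rangle$ is the HNN extension of $K\times F(a,b)/N$ in which $s$ conjugates $L\times1$ onto the graph of this homomorphism. This proves (2).

For (3), write $u$ as an alternating product of letters $s^{\pm1}$ and blocks $(\kappa,f)$, where $\kappa$ is a word in $Y_K$ and $f$ is a word in $a,b$. A Britton reduction across a block requires $\kappa\in L$. In that case, with $l$ as above, the reductions are
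$$s^{-1}(\kappa,f)s\to(\kappa,\pi(l))\ \text{ if }f\in N,\qquad s(\kappa,f)s^{-1}\to(\kappa,1)\ \text{ if }f^{-1}\pi(l)\in N .$$
Apply these while possible, merging adjacent blocks. Accept if a single block $(\kappa,f)$ remains, with $\kappa=1$ in $K$ and $f\in N$.

Each reduction removes two stable letters, so the procedure halts. A block arising from a subword of $u$ of length $n$ satisfies $|\kappa|\le n$ and $|f|\le Dn$, because reductions and merges preserve these inequalities. So all queries have length at most $2D|u|$. ∎

*Proof of Proposition 3.1.* Put $\theta(x_0)=b$. For $i\ge1$ take the first $k$ with $(g_k,h_k)=(x_0,x_i)$, and put
$$\theta(x_i)=\prod_{j=1}^{100}[a^{n_{k,j}},b].$$
This gives (1).

Extend $\theta$ by $\theta(a)=a$, and apply Lemma 3.3 to $W=\{\theta(r_k):k\ge0\}$. Each $\theta(r_k)$ lies in $\langle\!\langle R\rangle\!\rangle$, which gives (2).

Let $M$ be a model. Renaming $x_0$ as $b$ and eliminating the other $x_i$ by Tietze transformations gives $S_M=F(a,b)/N_M$, where $N_M$ is the normal closure of $W\cup\theta(M)$. By Lemma 3.3(1), $M^+=\langle\!\langle R\cup N_M\rangle\!\rangle$. Lemmas 3.2 and 3.3(2) now give embeddings
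$$F(X)/M\hookrightarrow S_M\hookrightarrow F(Y)/M^+$$
whose composite is induced by $\theta$. This is (3). Composing the two algorithms gives (4), with $C=32D$. ∎

## 4. A family of fixed points

Let $F_\infty=F(z_0,z_1,\dots)$. In this section and the next, $P\subseteq 2^{F_\infty}$ is an effectively closed set of normal subgroups of $F_\infty$ that is **linearly ordered by inclusion**.

### Data independent of $P$

Fix letters $y_0,y_1,\dots$. Let $(E_e)_{e\ge0}$ be a standard enumeration of the c.e. sets of implications in $F(y_0,y_1,\dots)$. Using Cantor's pairing function, rename the letters of $X\setminus\{x_0\}$ as
$$z_j=x_{2j+1},\qquad x_{e,j}=x_{2\langle e,j\rangle+2}.$$
Thus $F_\infty\le F(X)$ and $\|x_{e,j}\|>e$. Let $\iota_e$ be the homomorphism $y_j\mapsto x_{e,j}$.

Apply Proposition 3.1, once and for all, to
$$\mathcal H=\{(\iota_e(g),\iota_e(h)):e\ge0,\ (g,h)\in E_e\}.$$
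We obtain $Y,R,\theta$ and $C$. Identify $Y$ with an initial segment of $y_0,y_1,\dots$, and put
$$F=F(Y),\qquad\phi_e=\theta\circ\iota_e:F\to F,\qquad\zeta=\theta|_{F_\infty}:F_\infty\to F .$$

For $N\trianglelefteq F$ and $p\trianglelefteq F_\infty$, let $M_e(N,p)$ be the kernel of the surjection
$$F(X)\to\langle x_0\rangle*(F/N)*(F_\infty/p)$$
that sends $x_0\mapsto x_0$, $z_j\mapsto z_j$ and $x_{e,j}\mapsto y_j$ for $y_j\in Y$, and kills all other letters. Here $\langle x_0\rangle$ is infinite cyclic. The subgroup $M_e(N,p)$ is monotone in $N$ and in $p$.

The implications in $\mathcal H$ that come from an index $e'\ne e$ have their conclusions in $M_e(N,p)$. Therefore
$$\text{if }E_e\subseteq F\times F\text{ and }N\text{ satisfies }E_e,\text{ then }M_e(N,p)\text{ is a model.}\tag{2}$$

### A contraction

Let $e\ge C$. Run the algorithm of Proposition 3.1(4), answering its queries about $M_e(N,p)$ by the free product algorithm with oracles $N$ and $p$. This procedure makes sense, and halts, for *arbitrary subsets* $N\subseteq F$ and $p\subseteq F_\infty$. Let $T_e(N,p)\subseteq F$ consist of $1$ and the accepted reduced words.

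If $N$ and $p$ are normal subgroups and the hypothesis of (2) holds, then
$$T_e(N,p)=M_e(N,p)^+.\tag{3}$$

On input $u\neq1$, a query to $N$ has length at most $C|u|/(e+1)<|u|$. So if $N$ and $N'$ agree on words of length at most $k$, then $T_e(N,p)$ and $T_e(N',p)$ agree on words of length at most $k+1$.

Define
$$N^0_{e,p}=F,\qquad N^{k+1}_{e,p}=T_e(N^k_{e,p},p).$$
By induction, $N^k_{e,p}$ and $N^{k+1}_{e,p}$ agree on words of length at most $k$. Hence the sequence converges to a set $N_{e,p}$ such that
$$N_{e,p}\text{ and }N^k_{e,p}\text{ agree on words of length}\le k,\qquad T_e(N_{e,p},p)=N_{e,p}.\tag{4}$$
Membership in $N_{e,p}$ is decided, uniformly in $e$, by an algorithm that halts for every oracle $p$. At this stage $N_{e,p}$ is only a set of words.

### Choice of the index

For $e\ge C$ let $E'_e$ consist of all pairs
$$\bigl(g,\ \phi_e^{\,n}(h)\bigr),\qquad g,h\in F,\quad n=\max(|g|,|h|),$$
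for which
$$\forall p\in P\quad(g\in N_{e,p}\Rightarrow h\in N_{e,p}).\tag{5}$$
Put $E'_e=\emptyset$ for $e<C$.

By (E1) and (E2), $E'_e$ is c.e., uniformly in $e$ and in an index of $P$. By the recursion theorem with padding, we can compute from an index of $P$ an integer $e\ge C$ with
$$E_e=E'_e .$$
Fix this $e$, and drop it from the notation $\phi_e$, $M_e$, $N^k_{e,p}$, $N_{e,p}$.

The factor $\phi^n$ is included so that these implications hold in every approximation $N^k_p$, even in those that are still wrong about $g$ or $h$. This is the point of the next proof.

**Lemma 4.1.** *For $p\in P$, the set $N_p$ is a normal subgroup of $F$ satisfying $E_e$, and $N_p=M(N_p,p)^+$. If $p\subseteq p'$ in $P$, then $N_p\subseteq N_{p'}$.*

*Proof.* We prove by induction on $k$ that $N^k_p$ is a normal subgroup satisfying $E_e$ and that, if $k\ge1$,
$$\phi(N_p^{k-1})\subseteq N_p^k\subseteq N_p^{k-1}.\tag{6}$$
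The case $k=0$ is trivial.

Let $k\ge1$. By the induction hypothesis, (2) and (3), we have $N^k_p=M(N_p^{k-1},p)^+$. This is a normal subgroup containing $\phi(N^{k-1}_p)$. The second inclusion in (6) is trivial for $k=1$. For $k\geq2$ it follows from $N^{k-1}_p\subseteq N^{k-2}_p$ by monotonicity. From (6) at levels $1,\dots,k$ we get
$$\phi^k(F)\subseteq N^k_p,\qquad\phi(N^k_p)\subseteq N^k_p .$$

Now take $g,h$ satisfying (5), let $n=\max(|g|,|h|)$, and suppose $g\in N^k_p$.

- If $n\ge k$, then $\phi^n(h)\in\phi^k(F)\subseteq N^k_p$.
- If $n<k$, then $g\in N_p$ by (4), so $h\in N_p$ by (5), so $h\in N^k_p$ by (4). Hence $\phi^n(h)\in N^k_p$.

Thus $N_p^k$ satisfies $E_e$, and the induction is complete.

The sequence $(N^k_p)$ decreases, so its limit is $N_p=\bigcap_kN^k_p$. This is a normal subgroup satisfying $E_e$. Now (3) and (4) give $N_p=M(N_p,p)^+$. Finally, if $p\subseteq p'$, then $N^k_p\subseteq N^k_{p'}$ for all $k$, by induction and monotonicity. ∎

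Put $\Gamma_p=F/N_p$. By Lemma 4.1 and Proposition 3.1(3), $\theta$ induces an embedding
$$\langle x_0\rangle*\Gamma_p*(F_\infty/p)\hookrightarrow\Gamma_p.\tag{7}$$
It sends $x_0$ to $b$, and it is induced by $\phi$ and $\zeta$ on the other two factors. In particular
$$\phi^{-1}(N_p)=N_p,\qquad\zeta^{-1}(N_p)=p .$$
It also follows from (7) that $\Gamma_p$ is non-abelian, that $b\notin\phi(\Gamma_p)$, and that no nontrivial element of $\phi(\Gamma_p)$ commutes with $b$.

Call $Q\trianglelefteq F$ *stable* if $R\subseteq Q$ and $\phi^{-1}(Q)=Q$.

**Proposition 4.2.** *The proper stable subgroups of $F$ are exactly the $N_p$ with $p\in P$.*

*Proof.* We have seen that each $N_p$ is proper and stable. Conversely, let $Q\ne F$ be stable. For $g\in F$ put
$$Z(g)=\{p\in P:g\in N_p\}.$$
This set is clopen in $P$, and it is upward closed by Lemma 4.1. Since $P$ is a chain, the sets $Z(g)$ are linearly ordered by inclusion.

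We claim that
$$g\in Q\ \text{ and }\ Z(g)\subseteq Z(h)\quad\Longrightarrow\quad h\in Q.\tag{8}$$
Indeed, the inclusion is condition (5), so $(g,\phi^n(h))\in E_e$ for $n=\max(|g|,|h|)$. Proposition 3.1(2) gives
$$\phi^{n+1}(h)\in\langle\!\langle R,\phi(g)\rangle\!\rangle\subseteq Q .$$
Stability gives $h\in Q$.

Let $B\subseteq F$ be a finite set meeting both $Q$ and its complement. Choose $g\in B\cap Q$ with $Z(g)$ smallest, and $h\in B\setminus Q$ with $Z(h)$ largest. By (8) there is $p\in Z(g)\setminus Z(h)$. For this $p$ we have $N_p\cap B=Q\cap B$.

Thus the closed sets $\{p\in P:N_p\cap B=Q\cap B\}$ have the finite intersection property. By compactness, $Q=N_p$ for some $p\in P$. ∎

## 5. The finitely presented group

Define
$$\Lambda=\bigl\langle\,Y,t\ \bigm|\ R,\quad y^{t^3}=\phi(y),\quad[y,(y')^{t}]=[y,(y')^{t^2}]=1\quad(y,y'\in Y)\,\bigr\rangle .$$
We also write $\zeta$ for the composite $F_\infty\to F\to\Lambda$.

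**Theorem 5.1.** *The group $\Lambda$ has a finite two-generator presentation, computable from an index of $P$. The map $N\mapsto\zeta^{-1}(N)$ is an order isomorphism and a computable homeomorphism from $\mathcal Q(\Lambda)$ onto $P$.*

*Proof.* Let $G_0$ be the image of $F$ in $\Lambda$, and put $G_i=G_0^{t^i}$. Then $G_0,G_1,G_2$ commute pairwise, and $G_{i+3}\le G_i$.

*Two generators.* Put $\gamma=b\,a^t$, so that $\gamma^t=b^ta^{t^2}$. For a word $v$ in the commutator subgroup of $F(a,b)$,
$$v(\gamma,\gamma^t)=v(b,1)\,v(a,b)^t\,v(1,a)^{t^2}=v(a,b)^t .$$
By Proposition 3.1(1), each $\phi(y)=y^{t^3}$ is such a word. So each $y\in Y$ is an explicit word in $\gamma$ and $t$. Tietze transformations give the required presentation.

*The map takes values in $P$.* For $N\trianglelefteq\Lambda$ let $Q(N)$ be its preimage in $F$. It is stable, because $u$ and $\phi(u)$ are conjugate in $\Lambda$. If $Q(N)=F$, then $\Lambda/N$ is cyclic. Otherwise $Q(N)=N_p$ for some $p\in P$, by Proposition 4.2. In that case $\Lambda/N$ contains the non-abelian group $\Gamma_p$, and $\zeta^{-1}(N)=p$.

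*Surjectivity.* Let $p\in P$. Since $\phi$ is injective on $\Gamma_p$, we can form the ascending HNN extension of $\Gamma_p^3$ given by
$$(g_0,g_1,g_2)^t=(\phi(g_2),g_0,g_1).$$
The assignment $y\mapsto(y,1,1)$, $t\mapsto t$ respects the relations of $\Lambda$. Its kernel $N$ satisfies $Q(N)=N_p$.

*Injectivity.* Every element of $\Lambda$ is a product of elements of the $G_i$, $i\in\mathbb Z$, followed by a power of $t$. After conjugation by a large power of $t$, it takes the form
$$w=u_0\,u_1^t\,u_2^{t^2}\,t^k,\qquad u_i\in F .$$
We claim that if $Q(N)=N_p$, then
$$w\in N\iff k=0\ \text{ and }\ u_0,u_1,u_2\in N_p.\tag{9}$$

The implication from right to left is clear. For the converse, work in $\Lambda/N$, where $G_0\cong\Gamma_p$, and suppose $w=1$. Then $t^k\in G_0G_1G_2$ normalizes $G_0$, so $G_{|k|}=G_0$.

If $3\nmid k$, then $G_0$ is contained in $G_1$ or $G_2$, so it is abelian. This is false. If $k$ is a nonzero multiple of 3, then $G_0\le G_3$, which contradicts $b\notin\phi(\Gamma_p)$. Hence $k=0$.

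Conjugating by $t^3$ now gives
$$\phi(u_0)\,\phi(u_1)^t\,\phi(u_2)^{t^2}=1 .$$
The factor lying in $G_i$ also lies in the product of the other two subgroups, so it centralizes $G_i$. Thus each $\phi(u_i)$ commutes with $b$ in $\Gamma_p$. By (7), $u_i\in N_p$. This proves (9).

By (9), $N$ is determined by $p$. By (9) and Lemma 4.1, it depends monotonically on $p$. So the map is an order isomorphism. It is computable, and by (E3) its inverse is computable too. ∎

When $P$ is a single point, Theorem 5.1 says that every group with solvable word problem embeds in an isolated group. That case also follows from [O].

**Remark 5.2.** Theorem 5.1 applies equally to effectively closed chains of *subsets* of $\mathbb N$. Indeed, $I\mapsto\langle\!\langle z_j:j\in I\rangle\!\rangle$ is a computable order embedding, so (E3) applies. If the chain is nonempty, then $\Lambda$ is non-abelian, and the marked group $\Lambda$ itself corresponds to the least element of the chain.

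*Proof of Theorem 1.* Identify $\mathbb N$ with the set of finite binary strings. For $x\in2^{\mathbb N}$, let $I(x)$ be the set of strings $\sigma$ with $\sigma\le_{\rm lex}x{\restriction}|\sigma|$. The map $I$ is computable, and $x<_{\rm lex}x'$ implies $I(x)\subsetneq I(x')$. By (E3), $I$ is a computable homeomorphism from the given set onto an effectively closed chain. Apply Remark 5.2. ∎

## 6. The homeomorphism type and the rank

Write $\cong$ for computable homeomorphism. For an effectively closed set $P\subseteq2^{\mathbb N}$ put
$$P^*=\{0^\infty\}\cup\bigcup_{n\ge0}0^n1P .$$
This set is effectively closed, and $P^*=0P^*\sqcup1P\cong P^*\sqcup P$.

*Proof of Theorem 2.* Uniqueness follows by a standard absorption argument. Let $U$ be universal and let $P$ be effectively closed. Write $U\cong U'\sqcup P^*$ with $U'$ clopen in $U$. Then
$$U\cong U'\sqcup P^*\sqcup P\cong U\sqcup P .$$
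So if $U$ and $V$ are both universal, then $U\cong U\sqcup V\cong V$.

All four listed spaces are effectively closed. The first is universal by Theorem 1, and the second by construction. For the other two it suffices to find a clopen copy of $\mathcal G_2$.

If a finitely presented group maps onto $F_2$, the kernel is the normal closure of a finite set. The normal subgroups containing that kernel form a clopen copy of $\mathcal G_2$.

The subgroups of $F_2\times F_2$ containing the diagonal form a clopen set, since the diagonal is finitely generated. The map $N\mapsto\{(u,v):u^{-1}v\in N\}$ is a computable homeomorphism from $\mathcal G_2$ onto that set. ∎

*Proof of Theorem 3.* (1) Let $\alpha$ be a computable ordinal, and take a computable well-order of type $\omega^\alpha$. Its final segments form an effectively closed chain. Sending $\beta$ to the set of elements in positions $\ge\beta$ is a homeomorphism from the ordinal interval $[0,\omega^\alpha]$ onto this chain. The least element $\emptyset$ corresponds to the point $\omega^\alpha$, which has rank $\alpha$.

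By Remark 5.2, the associated group $\Lambda$ has rank $\alpha$ in $\mathcal Q(\Lambda)$. Since $\mathcal Q(\Lambda)$ is open, $\Lambda$ has rank $\alpha$ in $\mathcal G_m$. Hence $\mathcal G_m$ has rank at least $\omega_1^{CK}$. By Kreisel's theorem [K], every effectively closed set has rank at most $\omega_1^{CK}$.

(2) A point lies in the perfect kernel if and only if each of its basic neighbourhoods contains a nonempty perfect closed set. For a marked group given by a finite presentation, this is a $\Sigma^1_1$ condition.

For hardness, let $T\subseteq\mathbb N^{<\mathbb N}$ be a computable tree. Let $P_T$ be the set of binary sequences each of whose initial segments of the form $0^{j_0}1\cdots0^{j_k}1$ satisfies
$$(\lfloor j_0/2\rfloor,\dots,\lfloor j_k/2\rfloor)\in T .$$
The set $P_T$ is effectively closed, and it is uncountable exactly when $T$ has an infinite path.

Apply Theorem 1 to $P_T^*$. The resulting group $\Lambda$ corresponds to the least point $0^\infty$. This point lies in the perfect kernel exactly when $P_T$ is uncountable. We have thus computably reduced ill-foundedness of computable trees, which is $\Sigma^1_1$-complete, to our problem. ∎

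## 7. Consequences for computable topology

*Proof of Theorem 4.* **(1)** The Schröder–Urysohn theorem of [BR] states that a represented space computably embeds in the Hilbert cube if and only if it is computably second countable and strongly computably regular. A clopen subset of $\mathcal G_m$ is effectively closed in Cantor space, so it has all four properties.

Conversely, let $S$ have the four properties, and view it as a computably compact subset of the Hilbert cube. Enumerate all pairs $(U_n,V_n)$ of finite unions of rational balls such that $S\subseteq U_n\cup V_n$ and every ball of $U_n$ is formally disjoint from every ball of $V_n$. Formal disjointness means that the distance between the centres exceeds the sum of the radii.

The map $x\mapsto\{n:x\in U_n\}$ from $S$ to $2^{\mathbb N}$ is computable. It is injective, because clopen sets separate points in a compact totally disconnected metric space. By (E3), $S$ is computably homeomorphic to an effectively closed set. Now apply Theorem 1.

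**(2)** We use two known results. Feiner [Fe] constructed a c.e. presented Boolean algebra with no computable copy. Harrison-Trainor, Melnikov and Ng [HMN] proved that a countable Boolean algebra has a computable copy whenever its Stone space is homeomorphic to a computable Polish space.

Feiner's algebra is a quotient of the clopen algebra of $2^{\mathbb N}$ by a c.e. ideal. So its Stone space is an effectively closed set $P$, and $P$ is not homeomorphic to a computable Polish space.

Suppose a computable Polish space has an open subset homeomorphic to $\mathcal G_m$. By Theorem 1, it has a compact open subset $V$ homeomorphic to $P$. The set $V$ is a finite union of basic balls. Hence the terms of the dense computable sequence that lie in $V$ can be enumerated, and they are dense in $V$. As $V$ is compact, it is complete. So $V$ is a computable Polish space, which is a contradiction.

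For the last assertion, [BR] shows that computable open choice yields a dense computable sequence. A compatible metric on $\mathcal G_m$ is complete by compactness. If such a metric were computable as well, $\mathcal G_m$ would be a computable Polish space.

**(3)** Let $(\varphi_i)$ be the standard list of partial computable functions. Let $P$ consist of the $x\in2^{\mathbb N}$ such that, whenever $x$ begins with $0^n1$:

- $x(j)=0$ for all $j>2n+1$;
- $x(n+1+i)\ne\varphi_i(n+1+i)$ for every $i\le n$ for which the right side is defined.

The set $P$ is effectively closed and contains $0^\infty$. For each $n$, the points of $P$ beginning with $0^n1$ form a finite nonempty set of computable sequences. So $0^\infty$ is a limit of other computable points of $P$.

If $x=\varphi_i\in P$, the second condition prevents $x$ from beginning with $0^n1$ for any $n\ge i$. Therefore
$$x=0^\infty\iff x\text{ begins with }0^i.\tag{10}$$

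Let $\Lambda$ be given by Theorem 1. It corresponds to $0^\infty$. So it has solvable word problem, and it is a limit of proper quotients with solvable word problem.

Suppose we are given a program solving the word problem of a marked group $H$. Finitely many word tests decide whether $H\in\mathcal Q(\Lambda)$. If not, then $H\ne\Lambda$. If so, compose the program with the computable homeomorphism $\mathcal Q(\Lambda)\to P$ to obtain an index $i$ of the corresponding point. Then (10) decides whether $H=\Lambda$.

The characteristic function of $\{\Lambda\}$ is therefore Markov computable, and it is discontinuous on the marked groups with solvable word problem. ∎
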